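\documentclass[12pt,a4paper,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amssymb, amsmath, mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{definition}{Definition}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\Xr{X_{\rm reg}}
\def\tmin{\tau_{\min}}
\def\htop{h_{\rm top}}

\numberwithin{equation}{section}

\begin{document}
\title[Equilibrium states for Sinai billiard flows]{Equilibrium states for Sinai billiard flows\\ with infinite horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Sinai billiard flow on the two-torus, with finite or infinite horizon, has a unique measure of maximal entropy, which is Bernoulli and fully supported. The same holds for the equilibrium states of the geometric potentials with parameter $0\le t<1$. When the horizon is infinite, a first order phase transition occurs at $t=1$.
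\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A Sinai billiard describes a particle that moves on a flat torus and bounces off finitely many convex scatterers. It is an impulsive system: a linear flow drives the particle until it reaches a scatterer, and there the velocity jumps. The horizon is infinite if some trajectory never bounces, as happens with a single disc on the square torus. The smooth invariant measure is well understood for either kind of horizon; see \cite{CM}.

Other invariant measures are harder to study, because of the trajectories tangent to a scatterer. For finite horizon, Baladi and Demers \cite{BD20} proved that the collision map has a unique measure of maximal entropy if recurrence to tangencies is sparse, and Climenhaga and Day \cite{CD} removed this condition. Geometric potentials for the map are treated in \cite{BD22}. For the flow, Baladi, Carrand and Demers \cite{BCD}, building on \cite{Ca}, obtained existence and uniqueness under finite horizon and sparse recurrence. The methods of \cite{LM,LOP} apply to adapted measures, those which integrate the logarithm of the distance to the singularities, and these do not include all measures of positive entropy \cite{CDLZ}.

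With infinite horizon, the collision map has many measures of infinite entropy \cite{CT}, while the flow has finite entropy but is no longer uniformly hyperbolic. Demers and Liverani \cite[Problem 8.5]{DL} ask whether uniqueness and further properties can be proved for the measure of maximal entropy of this flow and for related equilibrium states. We give a positive answer for every table, with no condition on recurrence.\footnote{The bibliography of \cite{FH} lists a work entitled \emph{On the equilibrium states of an infinite horizon billiard: a transfer operator approach}. We have not been able to consult it, and cannot say how far it overlaps with the present paper.}

Part of our argument resembles the scheme by which Alves, Carvalho and V\'asquez \cite{ACV} obtain a variational principle for impulsive semiflows. They glue each point to its image under the impulse, so that the dynamics becomes continuous, and check that the set affected by this surgery is negligible for entropy. Their hypotheses fail at a tangency. We use a similar gluing, which is classical for billiards, and add the opposite surgery, splitting the phase space along tangent orbits. Continuity of the glued flow shows that the splitting creates no entropy. The main new step is that a time window centered at a tangency holds only half of the information of a typical window. This leads to a Markov coding of every ergodic measure of positive entropy, adapted or not.

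\subsection{Billiard flows}
Let $Q$ be obtained from $\T^2=\R^2/\Z^2$ by removing the interiors of finitely many (at least one) disjoint closed convex \emph{scatterers}, whose boundaries are $C^3$ curves of positive curvature $\kappa$. Let $\Omega$ be the quotient of $Q\times S^1$ that identifies each incoming vector on $\partial Q$ with its reflection. Then $\Omega$ is compact and metrizable, and the billiard flow $\Phi$ on it is continuous \cite{CM,DL}.

A visit of the particle to $\partial Q$ will be called a \emph{contact}. It is a \emph{collision} if it is transverse and a \emph{tangency} otherwise. Consecutive contacts are at least some time $\tmin>0$ apart. An orbit is \emph{regular} if it has no tangency and has infinitely many collisions in both the past and the future. We denote by $\mathcal C$ the union of the orbits with no collision, so that the \emph{horizon is infinite} exactly when $\mathcal C\ne\emptyset$.

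The curvature $u$ of a wave front obeys $u'=-u^2$ in flight and gains $2\kappa/\cos\varphi$ at a collision with angle $\varphi$ to the normal. We let tangencies leave it unchanged. For $z\in\Omega$ off the boundary, let $u_S(z)$ be the curvature at $z$ of the front that was flat at time $-S$. It is nondecreasing in $S$, and its limit $u(z)$ is the curvature of the unstable front. On the boundary we put $u=0$. For an invariant probability $\nu$ we write $h(\nu)$ for the entropy of $\Phi_1$ and
$$\chi(\nu)=\int u\,d\nu\in[0,+\infty]$$
for the Lyapunov exponent. Notice that $\chi(\nu)=0$ if and only if $\nu(\mathcal C)=1$. It is classical \cite{CM} that the Liouville measure $\lambda$ satisfies
\begin{equation}\label{eq.pesin}
0<h(\lambda)=\chi(\lambda)<\infty
\end{equation}
and induces a mixing probability $\mu_\lambda$ for the collision map.

\begin{maintheorem}\label{teo.usc}
For every Sinai billiard flow, $\nu\mapsto h(\nu)$ is bounded and upper semicontinuous, and $\nu\mapsto\chi(\nu)$ is lower semicontinuous, in the weak$^*$ topology.
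\end{maintheorem}

\subsection{Equilibrium states}
Given a continuous $g:\Omega\to\R$ and $t\ge0$, consider the pressure
$$P(g,t)=\sup_\nu\Big\{h(\nu)+\int g\,d\nu-t\chi(\nu)\Big\},$$
where $0\cdot\infty=0$. By Theorem~\ref{teo.usc} the supremum is attained. The measures attaining it are the \emph{equilibrium states} of $(g,t)$, and almost all their ergodic components are again equilibrium states. We call $g$ \emph{H\"older} if it is so as a function on $Q\times S^1$.

\begin{maintheorem}\label{teo.unique}
For every Sinai billiard flow, every H\"older $g$ and every $t\ge0$, at most one ergodic equilibrium state of $(g,t)$ has positive entropy. Such a state is Bernoulli and fully supported.
\end{maintheorem}

For the geometric potentials, that is, for $g=0$, we write $P(t)=P(0,t)$. The classical variational principle gives $P(0)=\htop(\Phi)$.

\begin{maintheorem}\label{teo.geometric}
Let $\Phi$ be any Sinai billiard flow.
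\begin{enumerate}
\item For $0\le t<1$ there is a unique equilibrium state $\nu_t$, and it is Bernoulli and fully supported. In particular, $\Phi$ has a unique measure of maximal entropy.
\item The map $t\mapsto\nu_t$ is continuous on $[0,1)$, and $P$ is $C^1$ on $(0,1)$ with $P'(t)=-\chi(\nu_t)$. As $t\to1^-$, we have $\nu_t\to\lambda$ and $P'(t)\to-\chi(\lambda)<0$.
\item If the horizon is infinite, then $P(t)=0$ for $t\ge1$. The equilibrium states for $t>1$ are the invariant probabilities on $\mathcal C$, and those for $t=1$ are their convex combinations with $\lambda$.
\end{enumerate}
\end{maintheorem}

This parallels the case of geodesic flows on rank one surfaces \cite{BCFT}, with $\mathcal C$ in the role of the flat geodesics. The last statement concerns the family of potentials studied in \cite{BCD}. Let $T$ be the collision map, taking each contact to the next, and let $\tau$ be the flight time.

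\begin{maintheorem}\label{teo.map}
For every Sinai billiard and every $0<s\le\htop(\Phi)$, exactly one $T$-invariant probability with $\int\tau\,d\mu<\infty$ maximizes $h_\mu(T)-s\int\tau\,d\mu$. It is Bernoulli and fully supported.
\end{maintheorem}

We do not obtain rates of mixing or analyticity of $P$, and we do not decide whether $\nu_0$ is adapted. The idea of reaching a Markov shift by discarding a boundary of small entropy goes back to Hofbauer \cite{Ho}, and was carried out for piecewise affine surface homeomorphisms by Buzzi \cite{Bu}. Uniqueness is deduced from homoclinic connections, as in \cite{BCS,LOP}. The paper ends with an example.

\section{Trajectories with a common itinerary}

From now on, $C$ denotes constants that may change from line to line. We work in the universal cover $\widetilde Q$ of $Q$, and read positions and velocities through its projection to the periodic table in $\R^2$. The components of $\partial\widetilde Q$ are lines, called \emph{walls}, each winding around a scatterer. A nontrivial deck transformation preserves at most one wall, as one sees by giving $Q$ a hyperbolic metric with geodesic boundary.

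On each wall we take as coordinate a continuous determination $\alpha\in\R$ of the angle of the normal $n$ pointing into the table. The \emph{state} at a contact is $\zeta=(\alpha,\varphi)$, with $|\varphi|\le\pi/2$. The outgoing velocity has angle $\omega=\alpha+\varphi$, and the reversed incoming velocity has angle $\bar\omega=\alpha-\varphi$. States on a wall are compared in the maximum norm.

\begin{definition}
A \emph{chain} is a finite or infinite sequence $(q_j)$ of contacts of a trajectory in $\widetilde Q$, in increasing order of time, such that no collision occurs between consecutive terms. Tangencies may be listed or omitted. The chain \emph{visits} the walls containing its terms. Its \emph{tangencies} are all those on the segments $[q_j,q_{j+1}]$, listed or not, and it is \emph{regular} if it has none.
\end{definition}

A limit of chains visiting given walls is again a chain visiting them. We write $v_j$ and $\tau_j$ for the velocity and the length of the flight from $q_j$ to $q_{j+1}$, and $\Delta$ for the difference between the data of two chains. The first lemma uses a finite version of the standard quadratic form $\langle dq,dv\rangle$.

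\begin{lemma}\label{le.contraction}
There are $C>0$ and $\theta\in(0,1)$ such that any two chains $(q_j)_{0\le j\le N}$ and $(q'_j)_{0\le j\le N}$ visiting the same walls satisfy
\begin{itemize}
\item[(a)] $|\Delta\zeta_j|\le C\theta^{\min\{j,N-j\}}$;
\item[(b)] $|\Delta\zeta_j|\le C(|\Delta\alpha_0|+|\Delta\alpha_N|)$;
\item[(c)] $\langle\Delta q_0,\Delta v_0\rangle\le C\theta^N$ and $\langle\Delta q_N,\Delta v_{N-1}\rangle\ge-C\theta^N$.
\end{itemize}
\end{lemma}

\begin{proof}
We first show that $|\Delta\omega_j|<\pi$ for $0\le j<N$. Let $K,K'\subset\R^2$ be the scatterers containing $q_j,q_{j+1}$. They are disjoint and convex, so all vectors from $K$ to $K'$ lie in an open half-plane. The angles of this half-plane form a set $J\subset\R$ of open intervals of length $\pi$, separated by gaps of length $\pi$. Take $c$ in the interior of $K$ and a continuous determination $\Theta(y)$ of the angle of $y-c$ on $\widetilde Q$, with $|\Theta-\alpha|<\pi/2$ on the $j$-th wall. Then $|\Theta-\omega_j|<\pi$ at $q_j$. This persists along the flight, because $y-c$ never points in the direction $-v_j$. The values of $\Theta$ on the next wall lie in one interval of $J$, and $\omega_j\in J$, so $\omega_j$ belongs to that interval. So does $\omega'_j$, which proves the claim.

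Hence $|\Delta\omega_j|\le\frac\pi2|\Delta v_j|$ and, reversing time, $|\Delta\bar\omega_{j+1}|\le\frac\pi2|\Delta v_j|$. It follows that all $|\Delta\zeta_j|$ are uniformly bounded and that
\begin{equation}\label{eq.zeta}
|\Delta\zeta_j|+|\Delta q_j|\le C(|\Delta v_{j-1}|+|\Delta v_j|),\qquad 0<j<N.
\end{equation}

Put $F_j=\langle\Delta q_j,\Delta v_j\rangle$ and $F_j^-=\langle\Delta q_j,\Delta v_{j-1}\rangle$, which are uniformly bounded. As $v_j-v_{j-1}=2\cos\varphi_j\,n_j$ and the scatterers are convex,
\begin{equation}\label{eq.form}
F_j\ge F_j^-,\qquad F^-_{j+1}-F_j=\tfrac12(\tau_j+\tau_j')|\Delta v_j|^2\ge\tmin|\Delta v_j|^2.
\end{equation}
So $F_j$ is nondecreasing and, by \eqref{eq.zeta}, $F_{j+1}-F_{j-1}\ge c_0|F_j|$ for a constant $c_0>0$. Thus positive values grow by the factor $1+c_0$ every two steps forward, and negative values grow likewise backward. Boundedness gives $-C\theta^{2j}\le F_j\le C\theta^{2(N-j)}$ with $\theta=(1+c_0)^{-1/4}$. This yields (c) and, with \eqref{eq.form} and \eqref{eq.zeta}, also (a). Finally,
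$$\tmin\max_j|\Delta v_j|^2\le F_N^--F_0\le(|\Delta q_0|+|\Delta q_N|)\max_j|\Delta v_j|,$$
which gives (b).
\end{proof}

The infinitesimal form of \eqref{eq.form} will also be useful. Along a smooth family of trajectories, $\langle \dot q,\dot v\rangle$ increases by $\tau|\dot v|^2$ in a flight and does not decrease at a collision, where the dot is the derivative in the parameter. For vectors leaving a wall,
\begin{equation}\label{eq.infinitesimal}
\langle \dot q,\dot v\rangle=\kappa^{-1}\cos\varphi\;\dot\alpha\,\dot\omega.
\end{equation}

\begin{lemma}\label{le.count}
Up to deck transformations, the chains with three terms and length at most $\ell$ visit at most $C\ell^4$ triples of walls, and all chains of length at most $\ell$ visit finitely many sequences of walls.
\end{lemma}

\begin{proof}
For small $\epsilon$, the $\epsilon$-neighborhood of the periodic table retracts onto the table. Cut $\partial Q$ into finitely many arcs of diameter less than $\epsilon$, and lift them to $\R^2$. Suppose that corresponding terms of two chains lie in the same arcs. Slide the terms along the arcs, join them by segments and retract. Lifting this homotopy shows that the chains visit the same walls, up to a deck transformation. It remains to count sequences of arcs modulo $\Z^2$.
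\end{proof}

The unit vectors tangent to a wall with a given orientation are parametrized by $\alpha\in\R$.

\begin{lemma}\label{le.tangent}
\begin{itemize}
\item[(a)] Given walls $W_0,\dots,W_n$ and an orientation of $W_0$, the tangent vectors to $W_0$ whose next $n$ contacts are collisions with $W_1,\dots,W_n$ form an open interval, possibly empty. The same holds for previous contacts.
\item[(b)] For each $\ell$, only finitely many trajectory segments in $Q$ of length in $(0,\ell]$ begin and end with a tangency.
\end{itemize}
\end{lemma}

\begin{proof}
Call \emph{fan} a $C^1$ family of vectors leaving a wall $W$, indexed by an open interval, with $\dot\alpha\dot\omega>0$. The tangent vectors form a fan. Consider any fan, say with $\dot\alpha>0$, and continue each vector as a straight ray in $\widetilde Q$ up to its first collision, if any. By convexity, no ray returns to $W$.

The rays with parameters $s_1<s_2$ are disjoint. Otherwise they would bound, together with an arc of $W$, a flat disc. Its angles on $W$ are $\pi/2-\varphi(s_1)$ and $\pi/2+\varphi(s_2)$, and the arc has total curvature $\alpha(s_1)-\alpha(s_2)$. By Gauss--Bonnet, the third angle would be $\omega(s_1)-\omega(s_2)<0$.

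Suppose that these two rays have their next contacts on the same wall $W'$. Up to those contacts, they bound with arcs of $W$ and $W'$ a compact disc which meets no other wall. A ray with parameter in $(s_1,s_2)$ cannot leave this disc, so it ends in a collision with $W'$. It has no earlier contact, since a line crossing a scatterer is not tangent to it. Therefore the parameters with next contact on $W'$ form an interval, and the contact can be a tangency only at its endpoints. Those giving a collision form an open interval, and the reflected vectors form a fan by \eqref{eq.infinitesimal}.

Induction and time reversal give (a). They also show that, for given walls and orientation, at most two tangent vectors collide with $W_1,\dots,W_{n-1}$ and are then tangent to $W_n$. So (b) follows from Lemma~\ref{le.count}.
\end{proof}

Next comes a version of Bunimovich's linear bound on complexity; compare \cite{Ch}. Its proof rests on the continuity of the glued flow.

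\begin{lemma}\label{le.complexity}
Consider an orbit segment in $\widetilde Q$ with endpoints off the boundary and with $k$ tangencies. The sufficiently close orbit segments without tangencies collide with at most $2k+1$ different sequences of walls.
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Such a sequence is determined by which of the $k$ tangencies turn into collisions. Take a small cross-section at the initial point $z$ and another just before the $i$-th tangency. In the latter, a smooth arc of tangent orbits separates the orbits that hit the scatterer from those that miss it. As $\Phi$ is a continuous flow, the holonomy between the sections is a local homeomorphism. We thus get $k$ simple arcs through $z$ in the first section. By Lemma~\ref{le.tangent}(b), once shortened they meet pairwise only at $z$. By the Schoenflies theorem, they cut a suitable small neighborhood of $z$ into $2k$ connected sectors. The sequence of walls is constant on each sector.
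\end{proof}

\section{Entropy: geometric and symbolic}

An ergodic measure of $\Phi$ which is not carried by regular orbits has zero entropy. Indeed, by recurrence, either it is carried by $\mathcal C$, where the flow is linear, or almost every orbit has infinitely many tangencies. By Lemma~\ref{le.tangent}(b) there are only countably many such orbits, so in the second case the measure is periodic.

\subsection{A split space}
Let $X$ be the set of sequences of walls $(W_j)_{j\in\Z}$, modulo deck transformations, all of whose finite blocks are visited by regular chains. Let $\sigma$ be the shift. For $x\in X$, the \emph{word} $x[i,j]$ is the class of $(W_i,\dots,W_j)$, and the same notation is used for the cylinder it defines. A \emph{letter} is the class $a$ of a triple visited by some chain, and $|a|$ is the infimum of the lengths of such chains. Since the deck group acts freely on pairs of distinct walls, a word with at least three walls is determined by its letters. So $X$ is a closed subshift on a countable alphabet.

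By Lemma~\ref{le.contraction}(a), each $x\in X$ is visited by a unique bi-infinite chain, and any chains visiting $x[-n,n]$ converge to it. Its state $\zeta_0$ and its flight time $\tau(x)=\tau_0$ vary by at most $C\theta^n$ on $x[-n,n]$. Thus $\pi(x)=(q_0,v_0)$ defines a continuous map $\pi:X\to\Omega$ with
$$\Phi_{\tau(x)}(\pi(x))=\pi(\sigma x).$$
Let $\Xr$ be the set of points whose chain is regular. The map $\pi$ is a Borel conjugacy between $\sigma|_{\Xr}$ and the collision map on regular orbits.

Let $\mathcal M$ be the set of finite $\sigma$-invariant measures with $\int\tau\,d\mu<\infty$. We extend entropy to finite measures by homogeneity. For $\epsilon>0$ and $p\ge0$,
\begin{equation}\label{eq.plogp}
-p\log p\le\epsilon|a|p+e^{-\epsilon|a|},
\end{equation}
and $\sum_ae^{-\epsilon|a|}<\infty$ by Lemma~\ref{le.count}. Hence the partition $\mathcal P$ into letters satisfies, for every probability $\mu\in\mathcal M$,
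\begin{equation}\label{eq.bound}
h(\mu)\le H_\mu(\mathcal P)\le2\epsilon\int\tau\,d\mu+C_\epsilon.
\end{equation}
In particular, the Shannon--McMillan--Breiman theorem applies. The following lemma has a finite horizon counterpart in \cite{CD}.

\begin{lemma}\label{le.singular}
If $\mu\in\mathcal M$ and $\mu(\Xr)=0$, then $h(\mu)=0$.
\end{lemma}

\begin{proof}
We may assume that $\mu$ is ergodic. By recurrence, almost every chain has infinitely many tangencies. So $\pi$ takes countably many values on a set of full measure, and some fiber $\pi^{-1}(z)$ has positive measure. By the ergodic theorem, it contains a set $E$ of positive measure on which $\sum_{j<n}\tau\circ\sigma^j\le Cn$ for all $n$. For $x\in E$, the word $x[0,n]$ is visited by regular trajectories arbitrarily close to the orbit of $z$ on any given bounded time interval. That orbit has $O(n)$ tangencies up to time $Cn$. By Lemma~\ref{le.complexity}, $E$ is covered by $O(n)$ cylinders $x[0,n]$, and therefore $h(\mu)=0$.
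\end{proof}

Each $\mu\in\mathcal M$ defines a finite $\Phi$-invariant measure $\hat\mu$ by
$$\int g\,d\hat\mu=\int_X\int_0^{\tau(x)}g(\Phi_s\pi x)\,ds\,d\mu(x).$$
Abramov's formula applies to the part of $\mu$ in $\Xr$, and the remaining part contributes no entropy on either side. So
\begin{equation}\label{eq.abramov}
h(\hat\mu)=h(\mu).
\end{equation}
Conversely, the restriction of a $\Phi$-invariant probability to the regular orbits equals $\hat\mu$ for a unique $\mu\in\mathcal M$ carried by $\Xr$.

\begin{lemma}\label{le.limit}
Let $\mu_n\in\mathcal M$ with $\sup_n\int\tau\,d\mu_n<\infty$. Along a subsequence, $\mu_n$ converges weakly to some $\mu\in\mathcal M$, with
$$\int\tau\,d\mu\le\liminf\int\tau\,d\mu_n\quad\text{and}\quad h(\mu)\ge\limsup h(\mu_n).$$
\end{lemma}

\begin{proof}
The masses are bounded, and the letters with $|a|>\ell$ have total measure at most $C/\ell$. By invariance the sequence is tight, which gives a limit $\mu$. The first inequality holds because $\tau$ is positive and continuous. Fix $N$ and apply \eqref{eq.plogp} to words of $N$ letters, replacing $|a|$ by the sum of the sizes of the letters. Choosing $\epsilon$ small, we see that the series defining $H_{\mu_n}(\mathcal P^N)$ have uniformly small tails. As cylinders are open and closed, $H_{\mu_n}(\mathcal P^N)\to H_\mu(\mathcal P^N)$. Since the entropy is $\inf_N H(\mathcal P^N)/N$, the second inequality follows.
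\end{proof}

\subsection{Proof of Theorem~\ref{teo.usc}}
Entropy is bounded by \eqref{eq.bound}, \eqref{eq.abramov} and $\tau\ge\tmin$. Let $\nu_n\to\nu$ with $h(\nu_n)$ convergent, and let $\hat\mu_n$ be the regular part of $\nu_n$. Then $\int\tau\,d\mu_n\le1$, and we take a limit $\mu$ as in Lemma~\ref{le.limit}. For continuous $g\ge0$, the inner integral in the definition of $\hat\mu$ is a nonnegative continuous function on $X$. Hence
$$\int g\,d\hat\mu\le\liminf\int g\,d\hat\mu_n\le\int g\,d\nu.$$
So $\hat\mu\le\nu$, and $h(\nu)\ge h(\hat\mu)=h(\mu)\ge\lim h(\mu_n)=\lim h(\nu_n)$.

Regarding $\chi$, suppose that $z$ and $\Phi_{-S}z$ are off the boundary. During $[-S,0]$, a nearby orbit has collisions close to those of $z$, and possibly further ones near its tangencies. Further collisions only increase the curvature of the front, so $u_S$ is lower semicontinuous at $z$. Thus the nonnegative function $u=\sup_Su_S$ is lower semicontinuous, and so is $\chi$. \qed

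\section{Time windows around tangencies}

\subsection{The potentials}
Fix a H\"older function $g$, a number $t\ge0$ and a constant $c$. On $\Xr$ define
\begin{equation}\label{eq.potential}
\psi(x)=\int_0^{\tau(x)}u(\Phi_s\pi x)\,ds,\qquad f(x)=c+\int_0^{\tau(x)}g(\Phi_s\pi x)\,ds-t\psi(x).
\end{equation}
On $X$, put $D=1+\tau$ if $t=0$ and $D=1+\tau+1/\cos\varphi$ if $t>0$.

\begin{lemma}\label{le.holder}
There is $\vartheta\in(0,1)$ such that, if $x,y\in\Xr$ and $x[-n,n]=y[-n,n]$ with $n\ge1$, then
$$|f(x)-f(y)|\le C\vartheta^n\max\{D(x),D(y)\}.$$
Moreover, $\log D$ is integrable whenever $\tau$ and $f$ are.
\end{lemma}

\begin{proof}
The two flights have endpoints and velocities within $C\theta^n$, which gives the bound for the term in $g$. Let $b(x)\in[0,1/\tmin]$ be the curvature of the unstable front just before the collision. Then
$$b\circ\sigma=\Big(\tau+\frac{\cos\varphi}{2\kappa+b\cos\varphi}\Big)^{-1},\qquad \psi+\log\cos\varphi=\log\big(\cos\varphi+\tau(2\kappa+b\cos\varphi)\big).$$
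Both right hand sides are uniformly Lipschitz in $(\tau,\cos\varphi,\kappa,b)$, and the first contracts in $b$ by at least the factor $(1+2\tmin\min\kappa)^{-2}$. So $b$ and $\psi+\log\cos\varphi$ have exponentially small variation on the cylinders $x[-n,n]$. The values of $\log\cos\varphi$ at $x$ and $y$ differ by at most $C\theta^n$ times the larger value of $1/\cos\varphi$. The last assertion follows from $\psi\ge-\log\cos\varphi-C$.
\end{proof}

We say that an ergodic probability $\mu\in\mathcal M$ is \emph{admissible} if $h(\mu)>0$ and $f\in L^1(\mu)$. By Lemma~\ref{le.singular}, it is carried by $\Xr$. By \eqref{eq.pesin}, $\mu_\lambda$ is admissible.

\subsection{Critical words}
Fix $\epsilon>0$ with $e^\epsilon\vartheta<1$.

\begin{definition}\label{def.safe}
A word $x[-n,n]$, $n\ge1$, is \emph{critical} if it is visited by a chain $(q_j)_{|j|\le n}$ which has exactly one tangency, and this tangency lies in $[q_0,q_1)$. The word is \emph{safe} if it is not critical and $D\le e^{\epsilon n}$ on its cylinder. We say that $x$ is \emph{$n$-safe at $k$} if $(\sigma^kx)[-n,n]$ is safe.
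\end{definition}

Being $n$-safe at $k$ depends only on $x[k-n,k+n]$, and implies being $n'$-safe at $k$ for all $n'\ge n$. The next lemma is the key estimate: it bounds the number of critical words by a sum where one would expect a product.

\begin{lemma}\label{le.sum}
Let $\mathcal U$ and $\mathcal V$ be finite sets of words and $\ell\ge1$. The number of critical words $x[-n,n]$ such that $x[-n,1]\in\mathcal U$, $x[-1,n]\in\mathcal V$ and $|x[-1,1]|\le\ell$ is at most
$$C\ell^4(\#\mathcal U+\#\mathcal V).$$
\end{lemma}

\begin{proof}
Each half of the word determines the central letter. So it suffices to treat one central letter, for which we fix a representative $(W_{-1},W_0,W_1)$. The tangency occurs on a wall $V$ such that either $V=W_0$, or $(W_0,V,W_1)$ is visited by a chain of length at most $\ell+C$. By Lemma~\ref{le.count} there are at most $C\ell^4$ choices of $V$ and of the orientation of the tangency. Fix one.

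By Lemma~\ref{le.tangent}(a), each word of $\mathcal U$ defines an open interval of tangent vectors to $V$, namely those whose previous contacts are the collisions prescribed by that word. Different words give disjoint intervals. Using future contacts, $\mathcal V$ gives a second family of disjoint open intervals. A critical word is determined by its two halves, and their intervals intersect. Two families of disjoint open intervals of $\R$, with $p$ and $q$ members, have at most $p+q$ intersecting pairs.
\end{proof}

For $L\ge1$, consider the increasing family of Borel sets
$$Y_L=\{x\in\Xr:\ x\text{ is $(|k|+L)$-safe at $k$, for all }k\in\Z\}.$$

\begin{proposition}\label{prop.tempered}
If $\mu$ is admissible, then $\mu(\bigcup_LY_L)=1$.
\end{proposition}

\begin{proof}
Let $h=h(\mu)$. We claim that, for almost every $x$ and all large $k$, we have $|x[k-1,k+1]|\le k$ and
$$\mu(x[0,k+1])\ge e^{-4hk/3},\qquad\mu(x[k-1,2k])\ge e^{-4hk/3},\qquad\mu(x[0,2k])\le e^{-5hk/3}.$$
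Only the middle inequality is not immediate from the ergodic and the Shannon--McMillan--Breiman theorems. To get it, choose $n_0$ so that the set of $y$ with $\mu(y[0,n])\ge e^{-7hn/6}$ for all $n\ge n_0$ has positive measure. The last visit $j<k$ of $x$ to this set satisfies $k-j=o(k)$, and $\mu(x[k-1,2k])\ge\mu(x[j,2k])$.

Let $E_k$ be the set of points which satisfy these four inequalities and for which $x[0,2k]$, centered at $k$, is critical. At most $e^{4hk/3}$ words of a given length have measure at least $e^{-4hk/3}$. So Lemma~\ref{le.sum} gives
$$\mu(E_k)\le Ck^4e^{4hk/3}e^{-5hk/3},$$
which is summable. Hence, almost surely, $x[0,2k]$ is not critical for large $k$. Besides, $\log D(\sigma^kx)=o(k)$, while $\tau$ and $\cos\varphi$ vary by at most $C\theta^k$ on $(\sigma^kx)[-k,k]$. Thus $x$ is $k$-safe at $k$ for all large $k$. The same argument works for negative times.

At each of the finitely many remaining times $k$, the point $x$ is $n$-safe for some $n$. Indeed, $D$ is bounded near $\sigma^kx\in\Xr$. Moreover, if all the words $(\sigma^kx)[-n,n]$ were critical, then in the limit the chain of $x$ would have a tangency on $[q_k,q_{k+1}]$. It remains to take $L$ larger than these finitely many values of $n$.
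\end{proof}

\section{An induced Markov shift}

Let $\mu_1$ and $\mu_2$ be admissible measures, not necessarily distinct, and put $\mu_0=\mu_\lambda$. We will code the three measures by a single Markov shift. Fix $L$ with $\mu_i(Y_L)>0$ for $i=0,1,2$. As the measures have no atoms, we may choose nonperiodic points $z_i\in Y_L$ on distinct orbits, with $z_i$ in the support of $\mu_i|_{Y_L}$. For $M>L$ define
$$R_i=Y_L\cap z_i[-M,M],\qquad R=R_0\cup R_1\cup R_2.$$
Then $\mu_i(R_i)>0$. For large $M$ the sets $R_i$ are disjoint, and the least return time to $R$ tends to infinity with $M$.

An \emph{edge} from $i$ to $j$, of \emph{length} $N$, is a word $x[-M,N+M]$, where $x\in R_i$ and its first return to $R$ is $\sigma^Nx\in R_j$. This defines a graph with three vertices and countably many edges. Let $(\Sigma,\bar\sigma)$ be the shift on its bi-infinite paths. Overlapping consecutive edges along the words $z_i[-M,M]$, each path spells a sequence of walls, with a junction at time $0$.

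\subsection{The Markov property}

\begin{proposition}\label{prop.markov}
If $M$ is large, every path spells a point of $R$ whose visits to $R$ are exactly the junction times. Thus $\bar\sigma$ is identified with the first return map on the set of points of $R$ that return infinitely often in both directions.
\end{proposition}

\begin{proof}
At a junction with vertex $i$, we translate the coordinates $(\alpha,\varphi)$ so that the state of $z_i$ is the origin. Choose $\delta_0,\gamma_0>0$ with the following two properties. First, each state of norm at most $\delta_0$ generates a regular chain visiting $z_i[-L,L]$. Second, for any two such states, with outgoing velocities $v$ and incoming velocities $v^-$,
\begin{equation}\label{eq.gamma}
\langle\Delta q,\Delta v\rangle=\gamma\,\Delta\alpha\,\Delta\omega,\qquad\langle\Delta q,\Delta v^-\rangle=-\bar\gamma\,\Delta\alpha\,\Delta\bar\omega,\qquad\text{for some }\gamma,\bar\gamma\ge\gamma_0.
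\end{equation}
This is possible because the coefficients are close to the value of $\kappa^{-1}\cos\varphi$ at $z_i$. Next choose $\delta>0$ much smaller than $\delta_0$. Finally, take $M$ so large that the states of the points of $z_i[-M,M]$ have norm at most $\delta/4$, and every edge satisfies $C\theta^N<\gamma_0\delta^2/4$, with $C$ as in Lemma~\ref{le.contraction}.

Fix an edge $e=x[-M,N+M]$, with $x$ as in its definition, and let $B=(-2\delta,2\delta)^2$.

\smallskip
\noindent\emph{Step 1}. \emph{Each $(\alpha_0,\alpha_N)\in B$ gives the endpoints of a unique chain visiting $x[0,N]$, and this chain is regular.}
\smallskip

Consider all chains visiting these walls with endpoints in $B$. By Lemma~\ref{le.contraction}(b), such a chain is a Lipschitz function of its endpoints. Comparing it with the chain of $x$, we see that its end states have norm at most $C\delta<\delta_0$. So it extends, with no new tangency, to a chain visiting $x[-L,N+L]$, and $q_0,q_N$ are collisions.

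It cannot have exactly one tangency. If that tangency were in $[q_k,q_{k+1})$, the word of $x$ of radius $\min\{k,N-k\}+L$ centered at $k$ would be critical, contradicting $x,\sigma^Nx\in Y_L$. The chains with two or more tangencies correspond to a finite set $Z\subset B$, by Lemma~\ref{le.tangent}(b).

Let $U\subset B$ correspond to the regular chains. It is nonempty, because of $x$, and closed in $B\setminus Z$, by the previous paragraph. It is also open. Indeed, varying $\varphi_0$ with $\alpha_0$ fixed makes $\langle\dot q,\dot v\rangle$ positive at $q_N$, so $(\alpha_0,\varphi_0)\mapsto(\alpha_0,\alpha_N)$ is a local diffeomorphism at a regular chain. As $B\setminus Z$ is connected, $U=B\setminus Z$.

The initial state is now a continuous injective function on all of $B$. By invariance of domain, it is a homeomorphism onto an open set. If some chain in this family had a tangency, its first tangency would persist along a curve of initial states, and $Z$ would be infinite. Hence $Z=\emptyset$.

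\smallskip
\noindent\emph{Step 2}. \emph{Every path spells a point of $\Xr$.}
\smallskip

Let $\varphi_e^+(\alpha_0,\alpha_N)$ and $\varphi_e^-(\alpha_0,\alpha_N)$ be the initial and the final angles of the chain in Step 1. They are continuous. Suppose that $\alpha_0=\delta$ and $\varphi^+_e\ge0$. Comparing with the chain of $x$, we get $\Delta\alpha_0\ge3\delta/4$ and $\Delta\omega_0\ge\delta/2$. By \eqref{eq.gamma}, this contradicts Lemma~\ref{le.contraction}(c) and the choice of $M$. The other three sides of $[-\delta,\delta]^2$ are treated alike, giving
$$\varphi_e^+(\delta,\cdot)<0<\varphi_e^+(-\delta,\cdot),\qquad\varphi_e^-(\cdot,-\delta)<0<\varphi_e^-(\cdot,\delta).$$
Consider a finite path $e_1\cdots e_n$ and junction positions $\beta_0,\dots,\beta_n\in[-\delta,\delta]$, with $\beta_0$ and $\beta_n$ prescribed. For $0<l<n$, the function
$$\varphi^-_{e_l}(\beta_{l-1},\beta_l)-\varphi^+_{e_{l+1}}(\beta_l,\beta_{l+1})$$
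is positive when $\beta_l=\delta$ and negative when $\beta_l=-\delta$. By the Poincar\'e--Miranda theorem these functions have a common zero, at which the chains fit together into a regular trajectory. By compactness of $[-\delta,\delta]^{\Z}$, the same equations can be solved for a bi-infinite path, and also for a one-sided infinite path with prescribed position at its end.

\smallskip
\noindent\emph{Step 3}. \emph{The visits to $R$ are the junction times.}
\smallskip

Let $y$ be spelled by a path in which $e$ occupies $[0,N]$. For $0\le k\le N$, the point $y$ is $(\min\{k,N-k\}+L)$-safe at $k$, because $x$ is and the relevant word lies in $e$. The same holds on every edge. So at each time $k$ the point $y$ is $(d+L)$-safe, where $d$ is the distance from $k$ to the nearest junction. Hence $y$ visits $R$ at every junction.

Let $0<j<N$. We show that $\sigma^jy\in R$ would imply $\sigma^jx\in R$, which is false. The two points agree on $[j-M,j+M]$. Consider the requirement of being $(|k-j|+L)$-safe at $k$. If the corresponding window lies in $[-L,N+L]$, the requirement is the same for $x$ and $y$. Otherwise $|k-j|\ge\min\{|k|,|k-N|\}$, and $x$ satisfies it because $x,\sigma^Nx\in Y_L$.
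\end{proof}

Let $\bar f=\sum_{k=0}^{N-1}f\circ\sigma^k$ be the induced potential on $\Sigma$, where $N$ is the return time, and define $\bar\tau$ similarly. If two paths share the edges with indices $-n,\dots,n$, where $n\ge0$, then Lemma~\ref{le.holder} and Definition~\ref{def.safe} give
\begin{equation}\label{eq.induced}
|\bar f(x)-\bar f(y)|\le2\sum_{d\ge0}C\vartheta^{n+d}e^{\epsilon(d+L)}\le C_L\vartheta^n,\qquad|\bar\tau(x)-\bar\tau(y)|\le C\theta^n.
\end{equation}
The last constant depends only on the table.

\subsection{Irreducibility}
We use Sinai's fundamental theorem, which holds for finite and infinite horizon; see \cite{BS} and \cite[Section 5.13]{CM}. \emph{Given a collision $p$ on a regular orbit and $A>0$, there is a neighborhood of $p$ in which, on every unstable curve $V$, at least half of the points, by length, have a local stable manifold extending at least $A|V|$ on both sides.} Recall that all forward iterates of $T$ are smooth on a local stable manifold, and that stable and unstable curves are uniformly transverse.

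\begin{lemma}\label{le.irreducible}
Any two vertices are joined by a path.
\end{lemma}

\begin{proof}
By recurrence of $\mu_i$ there is a closed path through $i$, and so Proposition~\ref{prop.markov} provides a periodic point $p\in R_i$. It is regular, hence hyperbolic. Let $W$ be a short local unstable manifold of $p$. Fill a small rhombus around $p$ with parallel unstable segments and apply the fundamental theorem with large $A$. By Fubini's theorem, the points whose local stable manifold meets $W$ form a set of positive $\mu_\lambda$-measure. By ergodicity, it contains a point $y\in\Xr$ which visits $R_0$ infinitely often in the future. The intersection point $x$ is regular, and it has the past walls of $p$ and the future walls of $y$.

Take a visit $n_-\le-M$ of $p$ to $R_i$ and a visit $n_+\ge M$ of $y$ to $R_0$. Then $x$ is $(k-n_++L)$-safe at every $k\ge n_+$. As $x$ is regular, there is $L'$ such that $x$ is $L'$-safe at every $k\in(n_-,n_+)$. Let $n\le n_--L'$ be another visit of $p$ to $R_i$. At $k\le n_-$, the point $x$ is $(\min\{|k-n|,n_--k\}+L)$-safe, because $p$ is and the relevant words agree. Altogether, $x$ is $(|k-n|+L)$-safe at every $k$, so $\sigma^nx\in R_i$. Symmetrically, $x$ visits $R_0$ at some positive time. This gives a path from $i$ to $0$. Exchanging stable and unstable manifolds gives one from $0$ to $i$.
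\end{proof}

\subsection{The Gibbs measure}
As there are only three vertices, $\Sigma$ is finitely irreducible in the sense of Mauldin and Urba\'nski. We recall the following facts from \cite[Chapter 2]{MU}. They pass to two-sided shifts by Sinai's lemma, which makes a potential one-sided by adding the coboundary of a bounded function.

For a potential satisfying \eqref{eq.induced}, the pressure $\bar P$ is the supremum of the pressures of the subshifts with finitely many edges. If $\bar P<\infty$, there is an ergodic invariant probability $m$ such that
\begin{equation}\label{eq.gibbs}
C^{-1}\le m(w)\exp\Big(n\bar P-\sum_{l<n}\bar f(\bar\sigma^lx)\Big)\le C
\end{equation}
for every cylinder $w$ of $n$ edges and every $x\in w$. In particular, on the paths through a given vertex at time $0$, the measure $m$ is equivalent to a product of measures on pasts and futures. Moreover, the logarithm of the conditional probability of an edge given its past is H\"older. So the conditional laws of the future, given two pasts with the same last $n$ edges, are exponentially close in total variation.

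\begin{proposition}\label{prop.unique}
Assume that $h(\mu)+\int f\,d\mu\le0$ for every invariant probability supported on a compact subset of $\Xr$. Then this inequality holds for all admissible measures, with equality for at most one. If $\mu$ gives equality, it charges every cylinder charged by $\mu_\lambda$.
\end{proposition}

\begin{proof}
The orbits coded by finitely many edges form a compact subset of $\Xr$. So the assumption, the variational principle and Abramov's formula give $\bar P\le0$. For $i=1,2$, let $\bar\mu_i$ be the normalized restriction of $\mu_i$ to $R$, seen on $\Sigma$. It integrates $\bar f$, and
$$h(\bar\mu_i)+\int\bar f\,d\bar\mu_i=\frac1{\mu_i(R)}\Big(h(\mu_i)+\int f\,d\mu_i\Big).$$
By \eqref{eq.gibbs} with $n=1$, the partition into edges has finite $\bar\mu_i$-entropy. Summing over cylinders of $n$ edges and using \eqref{eq.gibbs} again, we obtain
$$0\le\sum_w\bar\mu_i(w)\log\frac{\bar\mu_i(w)}{m(w)}\le C+n\Big(\bar P-h(\bar\mu_i)-\int\bar f\,d\bar\mu_i\Big).$$
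This proves the inequality for $\mu_i$. In the case of equality the relative entropies are bounded. Then $\bar\mu_i\ll m$, and $\bar\mu_i=m$ by ergodicity. An ergodic measure is determined by the measure it induces on $R$, so equality for both $i=1,2$ forces $\mu_1=\mu_2$.

Finally, given a cylinder of positive $\mu_\lambda$-measure, we may choose $L$, $z_0$ and $M$ so that it contains $R_0$, and $m(R_0)>0$.
\end{proof}

\subsection{The Bernoulli property}
Suppose that $\mu=\mu_1$ gives equality in Proposition~\ref{prop.unique}, and let $\nu$ be $\hat\mu$ normalized. Then $(\Phi,\nu)$ is the special flow over $(\Sigma,m)$ with roof $\bar\tau$, and $(\sigma,\mu)$ is the tower of height $N$. The next proof uses the classical interpretation of temporal distance as an area; see \cite[Chapter 6]{CM}.

\begin{lemma}\label{le.weak}
Both $(\Phi,\nu)$ and $(\sigma,\mu)$ are weakly mixing.
\end{lemma}

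\begin{proof}
Let $a\ne a'$ be pasts ending at the vertex $0$, and $b\ne b'$ futures starting there. Put
$$\Gamma=\sum_{k\in\Z}\big[\tau(\sigma^k(ab))-\tau(\sigma^k(a'b))-\tau(\sigma^k(ab'))+\tau(\sigma^k(a'b'))\big].$$
The series converges, and $|\Gamma|\le C\theta^{n/2}$ if $a$ and $a'$ share their last $n$ edges. We claim that $\Gamma\ne0$.

By Step 2 above and Lemma~\ref{le.contraction}(a,b), the initial states of the regular trajectories that follow a given future form a Lipschitz graph over $[-\delta,\delta]$. The same holds for pasts. Graphs of different futures are disjoint, as are graphs of different pasts, and those of $a$ and $b$ meet only at the state of $ab$. So arcs of the four graphs form a Jordan curve. Let $r$ be arclength on the walls. Along the graph of a future, the first variation of length gives
$$d(\tau_0+\dots+\tau_{n-1})=\sin\varphi_n\,dr_n-\sin\varphi_0\,dr_0.$$
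The integral of the first term on the right tends to $0$. Indeed, by Lemma~\ref{le.contraction}(a,b), $r_n$ is injective along the graph and its range has length at most $C\theta^n$. With the analogous formula for pasts, $\Gamma$ is the integral of $\sin\varphi\,dr$ around the Jordan curve. Up to sign, this is the enclosed area in the coordinates $(r,\sin\varphi)$, which proves the claim.

An eigenfunction of the flow with frequency $\beta$ gives a measurable $E:\Sigma\to S^1$ with $E\circ\bar\sigma=e^{\mathrm i\beta\bar\tau}E$. By Lusin's theorem, $E$ is continuous on a compact set of measure greater than $1/2$. Any two typical paths visit this set simultaneously at arbitrarily large positive and negative times. Hence, for typical paths $x,y$ with the same future,
$$E(y)/E(x)=\exp\Big(\mathrm i\beta\sum_{k\ge0}\big[\tau(\sigma^kx)-\tau(\sigma^ky)\big]\Big),$$
and a corresponding formula holds for paths with the same past. By the product structure of $m$, we get $e^{\mathrm i\beta\Gamma}=1$ for almost all $(a,a',b,b')$. As $h(m)>0$, the graph is not a single cycle, and \eqref{eq.gibbs} shows that $\Gamma$ takes arbitrarily small nonzero values on sets of positive measure. So $\beta=0$.

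For an eigenfunction of $(\sigma,\mu)$ with eigenvalue $e^{\mathrm i\beta}$, the same argument shows that it equals a constant $E_i$ almost everywhere on each $R_i$. Thus $E_j=e^{\mathrm i\beta N}E_i$ for every edge from $i$ to $j$ of length $N$. These constants then define an eigenfunction for $\mu_\lambda$, which is mixing. So $e^{\mathrm i\beta}=1$.
\end{proof}

For bounded roofs, results like the next one are due to Ratner \cite{Ra} and to Ledrappier, Lima and Sarig \cite{LLS}. Our roof is unbounded, so we argue by coupling. From Ornstein's theory \cite{Or} we use that very weak Bernoulli processes are Bernoulli, that an increasing limit of Bernoulli factors is Bernoulli, and that a flow is Bernoulli if its time-one map is.

\begin{lemma}\label{le.bernoulli}
Both $(\Phi,\nu)$ and $(\sigma,\mu)$ are Bernoulli.
\end{lemma}

\begin{proof}
By Sinai's lemma and \eqref{eq.induced}, we may replace $\bar\tau$ by a cohomologous H\"older roof which depends only on the edges $(e_l)_{l\le0}$. The two roofs differ by at most a constant depending on the table, so the new one exceeds $1$ if $M$ is large. Let $\xi_k$ be the pair formed by the edges up to the current one and the height, at time $k$. Then $\xi_0$ determines $\xi_k$ for $k\le0$.

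Let $\mathcal Q$ be a finite partition defined by finitely many of the last edges and finitely many cutting heights. An increasing sequence of such partitions generates under the time-one map. Denote by $\Lambda_\xi$ the law of the $\mathcal Q$-name of length $n$ given $\xi_0=\xi$, and by $\Lambda$ its unconditional law. The past of the $\mathcal Q$-process is a function of $\xi_0$, and Ornstein's distance $\bar d$ is convex. So $\mathcal Q$ is very weak Bernoulli if
\begin{equation}\label{eq.vwb}
\int\bar d(\Lambda_\xi,\Lambda)\,d\nu\to0\quad\text{as }n\to\infty.
\end{equation}

Given $\eta>0$, take a countable partition $\mathcal A$ of the values of $\xi_0$, in each atom of which the heights differ by less than $\eta$ and sufficiently many last edges agree. Two values in one atom can be coupled so that, with probability at least $1-\eta$, they have the same future edges and reach each successive roof within time $2\eta$ of each other. On this event, the names differ at time $k$ only if the first orbit is then within $2\eta$ of the floor, the roof or a cutting height. This last set has $\nu$-measure at most $C\eta$. Writing $\Lambda_A$ for the average of $\Lambda_\xi$ over $A\in\mathcal A$, we deduce from the invariance of $\nu$ that, for all $n$,
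\begin{equation}\label{eq.coupling}
\int\bar d(\Lambda_\xi,\Lambda_{\mathcal A(\xi)})\,d\nu\le C\eta.
\end{equation}

By Lemma~\ref{le.weak}, there is an integer $k\ge1$ with
$$\sum_{A,A'}\big|\nu(\xi_0\in A,\ \xi_k\in A')-\nu(A)\nu(A')\big|<\eta.$$
Given $\xi_0\in A$, the law of the name starting at time $k$ is the conditional average of $\Lambda_{\xi_k}$. By \eqref{eq.coupling}, on average over $A$ it is within $C\eta$ of $\sum_{A'}\nu(\xi_k\in A'\mid\xi_0\in A)\Lambda_{A'}$. On average, this is in turn within $\eta$ of $\Lambda$. The first $k$ symbols contribute at most $k/n$ to $\bar d$. Using \eqref{eq.coupling} once more, the integral in \eqref{eq.vwb} is at most $C\eta+k/n$, which proves \eqref{eq.vwb}.

For $(\sigma,\mu)$ the proof is the same, with the roof $N$ and integer heights, which now agree exactly under the coupling.
\end{proof}

\subsection{Proof of Theorem~\ref{teo.unique}}
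Take $f$ as in \eqref{eq.potential}, with $c=0$ and with $g-P(g,t)$ in place of $g$. If $\mu\in\mathcal M$ is a probability on $\Xr$ and $\nu$ is $\hat\mu$ normalized, then
$$h(\mu)+\int f\,d\mu=\Big(h(\nu)+\int g\,d\nu-t\chi(\nu)-P(g,t)\Big)\int\tau\,d\mu\le0.$$
An ergodic equilibrium state of positive entropy is carried by regular orbits, and it has finite exponent if $t>0$. So it comes from an admissible measure giving equality. By Proposition~\ref{prop.unique} it is unique, and by Lemma~\ref{le.bernoulli} it is Bernoulli. Given a nonempty open set in $\Omega$, there is a cylinder of positive $\mu_\lambda$-measure all of whose initial flights meet it. So the state is fully supported. \qed

\subsection{Proof of Theorem~\ref{teo.geometric}}
For $t<1$, we have $P(t)\ge(1-t)\chi(\lambda)>0$ by \eqref{eq.pesin}. Hence every equilibrium state has positive entropy, and item (1) follows from Theorems~\ref{teo.usc} and~\ref{teo.unique}.

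The collision map is smooth near any compact invariant subset of $\Xr$, and there Ruelle's inequality reads $h(\mu)\le\int\psi\,d\mu$. Proposition~\ref{prop.unique}, applied to $f=-\psi$, extends it to all admissible measures. Therefore
\begin{equation}\label{eq.ruelle}
h(\nu)\le\chi(\nu)\quad\text{for every invariant probability }\nu.
\end{equation}
So $P(1)=0$, and by Theorem~\ref{teo.unique} the only ergodic equilibrium state of positive entropy at $t=1$ is $\lambda$. Those of zero entropy are the ones with $\chi=0$, that is, the ergodic measures on $\mathcal C$. For $t>1$, \eqref{eq.ruelle} gives $h-t\chi\le0$, with equality exactly when $\chi=0$. This proves item (3).

We are left with item (2). Being finite and convex, $P$ is continuous on $(0,\infty)$. Let $h_0$ be the supremum of the entropies of the flow-invariant probabilities that come from compact subsets of $\Xr$. Proposition~\ref{prop.unique}, applied to $f=-h_0\tau$, gives $P(0)=h_0$. These measures have finite exponent, so $P$ is continuous at $0$ as well. As $h(\nu_t)\ge P(t)$, Theorem~\ref{teo.usc} now shows that $\nu_t\to\nu_0$ when $t\to0$.

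Let $t_n\to t\in(0,1]$ with $0<t_n<1$. Pass to a subsequence along which $\nu_{t_n}\to\nu$, $h(\nu_{t_n})\to h_\infty$ and $\chi(\nu_{t_n})\to\chi_\infty$. By Theorem~\ref{teo.usc}, $h_\infty\le h(\nu)$ and $\chi_\infty\ge\chi(\nu)$. Hence
$$P(t)=h_\infty-t\chi_\infty\le h(\nu)-t\chi(\nu)\le P(t).$$
So $\nu$ is an equilibrium state and $\chi_\infty=\chi(\nu)$. If $t<1$, then $\nu=\nu_t$. Thus $\nu_t$ and the subgradient $-\chi(\nu_t)$ of $P$ are continuous on $(0,1)$, and $P$ is $C^1$ there. If $t=1$, then $\nu$ is the sum of $p\lambda$ and a measure on $\mathcal C$, for some $p\in[0,1]$, and $\chi_\infty=p\chi(\lambda)$. However, by \eqref{eq.ruelle},
$$(1-t_n)\chi(\nu_{t_n})\ge P(t_n)\ge(1-t_n)\chi(\lambda).$$
So $p=1$, and $\nu=\lambda$. \qed

\subsection{Proof of Theorem~\ref{teo.map}}
Let $p$ be the supremum in the statement. The collision measure of $\nu_0$ shows that $p\ge0$. Measures on nonregular orbits, whether for $T$ or for $\sigma$, have zero entropy and so give values at most $-s\tmin$. We may therefore take a maximizing sequence of probabilities on $\Xr$. By \eqref{eq.bound} with $\epsilon=s/4$, the number $p$ is finite and $\int\tau$ is bounded along this sequence. Lemma~\ref{le.limit} gives a probability $\mu$ on $X$ with $h(\mu)-s\int\tau\,d\mu\ge p$. By the previous remark it is carried by $\Xr$, so it is a maximizer.

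Almost every ergodic component of a maximizer is a maximizer, and has entropy at least $s\tmin>0$. The result now follows from Proposition~\ref{prop.unique} and Lemma~\ref{le.bernoulli}, applied to $f=-p-s\tau$. \qed

\section{An example}

Let $Q$ be the torus $\R^2/\Z^2$ minus the disc of radius $0<\rho<1/2$ centered at $(1/2,1/2)$. The horizontal lines of height $|y|\le1/2-\rho$ have no collision, so the horizon is infinite for every $\rho$. By Theorem~\ref{teo.geometric}, the flow has a unique measure of maximal entropy, which is Bernoulli and fully supported. The pressure is positive on $[0,1)$ and vanishes on $[1,\infty)$, with one-sided slopes $-\chi(\lambda)$ and $0$ at $t=1$. At that parameter each of these horizontal orbits carries an equilibrium state, alongside $\lambda$. So the condition of positive entropy cannot be dropped from Theorem~\ref{teo.unique}.

Now place the same disc in a unit square with reflecting sides. Unfolding gives a Sinai billiard with four discs on a torus of side $2$, and the flow in the square is its quotient by a group of order $4$. Every invariant probability of the quotient lifts to one with the same entropy. Therefore the billiard flow in the square also has a unique measure of maximal entropy. Being a factor of a Bernoulli flow, it is Bernoulli.

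\end{document}
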